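\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\bp}{\mathbf p}
\newcommand{\sY}{\mathsf Y}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
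\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The plasma-vacuum problem with collinear fields]{Well-posedness of the three-dimensional incompressible plasma-vacuum problem under the Rayleigh-Taylor sign condition at collinear points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the plasma-vacuum interface problem of incompressible ideal magnetohydrodynamics in three dimensions, with a nontrivial vacuum magnetic field and with no assumption of symmetry or on the shape of the interface. We prove local well-posedness for smooth data when the Rayleigh-Taylor sign condition holds at those points where the two magnetic fields are collinear. This answers the incompressible case of a question of Trakhinin, which Gu had settled under axial symmetry. We then weaken the hypothesis to a condition involving the Lie brackets of the vacuum field with the two Els\"asser derivatives. It admits data for which both classical stability conditions fail at the same point.
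\end{abstract}

\maketitle

\section{Introduction}
\subsection{Eulerian formulation}
Let the vessel $\mathcal D$ be a smooth domain in a flat torus $\T^3$ with arbitrary periods. This includes bounded domains of $\R^3$ and periodic cylinders. The plasma occupies $\Omega(t)\Subset\mathcal D$, with boundary $\Gamma(t)$ and outward unit normal $n$. The vacuum is $\Omega_v(t)=\mathcal D\setminus\overline{\Omega(t)}$. The velocity $u$, the magnetic field $B$, the total pressure $q$ and the vacuum field $\cB$ satisfy
\begin{equation}\label{mhd}
\begin{cases}
\pa_tu+u\cdot\nabla u+\nabla q=B\cdot\nabla B,\quad \Div u=0&\text{in }\Omega(t),\\
\pa_tB+u\cdot\nabla B=B\cdot\nabla u,\quad \Div B=0&\text{in }\Omega(t),\\
\curl\cB=0,\quad\Div\cB=0&\text{in }\Omega_v(t),\\
B\cdot n=\cB\cdot n=0,\quad q=\frac12|\cB|^2&\text{on }\Gamma(t).
\end{cases}
\end{equation}
The interface moves with normal velocity $u\cdot n$. As in \cite{Gu}, the wall $\pa\mathcal D$ is a perfect conductor. Thus $\cB$ is tangent to it, and Faraday's law conserves the magnetic fluxes in the vacuum:
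\begin{equation}\label{flux}
\int_{\Omega_v(t)}\cB\cdot A\,dx=\mathfrak f([A])\quad\text{for every curl-free field }A.
\end{equation}
Here $\mathfrak f$ is a given, time-independent linear functional on the first de Rham cohomology of the vacuum region. By Hodge theory, $\Gamma(t)$ and $\mathfrak f$ determine $\cB$. In the axially symmetric case $\cB=C(t)e_\theta/r$ of \cite{Gu}, \eqref{flux} is the evolution law for $C(t)$.

\subsection{Lagrangian reformulation}
Write $\Omega=\Omega(0)$, $\Gamma=\pa\Omega$, and let $\eta(t):\Omega\to\Omega(t)$ be the flow map. Put
\[
X=B_0\cdot\nabla,\qquad Z_\pm=\pa_t\pm X .
\]
The field $X$ is tangent to $\Gamma$, and $Z_+$ commutes with $Z_-$. As in \cite{GW,Gu}, the induction equation is solved by $B\circ\eta=X\eta$. Following the idea of \cite{Lin}, we drop the incompressibility constraint and recover it afterwards. Given any $\bp=(\eta,X,\mathfrak f)$ with $X$ tangent to $\Gamma$ and $\eta$ near the identity, define $z_\pm=(Z_\pm\eta)\circ\eta^{-1}$, define $\cB$ as above, and let
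\begin{equation}\label{press}
\Delta q=-\tr(\nabla z_+\nabla z_-)\ \text{ in }\eta(t,\Omega),\qquad q=\tfrac12|\cB|^2\ \text{ on }\eta(t,\Gamma).
\end{equation}
The problem becomes
\begin{equation}\label{lag}
\Phi(\bp):=Z_+Z_-\eta+(\nabla q)\circ\eta=0,\qquad (\eta,\pa_t\eta)|_{t=0}=(\mathrm{id},u_0).
\end{equation}
Indeed, a solution of \eqref{mhd}--\eqref{flux} satisfies \eqref{lag} with $z_\pm=u\pm B$. Conversely, \eqref{lag} says that $(\pa_t+z_\pm\cdot\nabla)z_\mp+\nabla q=0$. Together with \eqref{press} this gives $(\pa_t+z_\pm\cdot\nabla)\Div z_\mp=0$. So divergence-free data yield a solution of \eqref{mhd}--\eqref{flux}.

We denote by $Y(t)$ the pull-back to $\Gamma$ of the tangent field $\cB|_{\Gamma(t)}$. On $\Gamma(t)$ we set
\begin{equation}\label{aW}
a=-\pa_n\big(q-\tfrac12|\cB|^2\big),\qquad
W_\pm=\pa_t\cB+(u\pm B)\cdot\nabla\cB-\cB\cdot\nabla(u\pm B).
\end{equation}
The fields $W_\pm$ are tangent to $\Gamma(t)$, and their pull-backs are $[Z_\pm,Y]$. The values of $a$ and $W_\pm$ at $t=0$ are determined by the data.

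\subsection{Previous works}
Two stability conditions go back to Trakhinin \cite{T10}: non-collinearity, $B\times\cB\ne0$, and the Rayleigh-Taylor sign condition, $a>0$. Under the first, the compressible problem was solved by Secchi and Trakhinin \cite{ST}. The incompressible problem was solved by Sun, Wang and Zhang \cite{SWZ} for graphs and by Liu and Xin \cite{LX} for general interfaces; see Liu and Luo \cite{LL} for two dimensions. Under the second, a priori estimates appear in \cite{HL,Hao}. For $\cB\equiv0$, well-posedness is due to Gu and Wang \cite{GW}, and at low regularity to Ifrim, Pineau, Tataru and Taylor \cite{IPTT}; see also \cite{HY}.

Trakhinin \cite{T16} proposed to require $a>0$ only where $B\times\cB=0$. He showed that the frozen coefficient problem is ill-posed when both conditions are violated. The result closest to ours is that of Gu \cite{Gu}, who proved well-posedness in $H^4$ under this mixed condition for axially symmetric flows with an azimuthal vacuum field. Without symmetry, the problem is stated as open in \cite{T18}, even when $a>0$ everywhere; see \cite{STW} for a recent account of the literature. Liu and Xin \cite{LX} point out the obstruction: the vacuum field is not frozen into the flow, and this produces a term which the energy does not control.

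The interface equation turns out to be weakly hyperbolic with double characteristics. Our condition \eqref{cond2} below is modelled on the strict form of the Ivrii-Petkov-H\"ormander condition \cite{IP,Ho77}. However, the double characteristic set here need not be a manifold, its spectral type may change, and bicharacteristics may be tangent to it. Nishitani \cite{Ni18} treats a change of type under a similar condition, in Gevrey classes and without tangent bicharacteristics. Such bicharacteristics can cause ill-posedness \cite{Ni22,BN}. The preprint \cite{Be} states a result of this kind for a model with positive trace, which we have not compared with our operator. We use none of these results, and prove the required estimate directly.

\section{Main Result}
Throughout, $\Omega\Subset\mathcal D$ is smooth, $u_0,B_0\in C^\infty(\overline\Omega)$ are divergence free, $B_0\cdot n=0$ on $\Gamma$, and $\mathfrak f$ is arbitrary. We write $\cB_0$ for the initial vacuum field.

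\begin{theorem}\label{thm1}
Suppose that at $t=0$
\begin{equation}\label{cond1}
a>0\quad\text{at every point of $\Gamma$ where }B_0\times\cB_0=0 .
\end{equation}
Then \eqref{mhd}--\eqref{flux} has a unique smooth solution on some interval $[0,T_0]$ with $T_0>0$. The same $T_0$ serves for all data in a $C^\infty$ neighborhood of $(\Omega,u_0,B_0,\mathfrak f)$, and the solution depends continuously on the data in $C^\infty$.
\end{theorem}

\begin{theorem}\label{thm2}
The conclusions of Theorem \ref{thm1} hold under the following weaker hypothesis. At $t=0$, for every unit vector $\xi$ tangent to $\Gamma$ with $B_0\cdot\xi=\cB_0\cdot\xi=0$, the numbers $w_\pm=W_\pm\cdot\xi$ satisfy
\begin{equation}\label{cond2}
\text{either}\quad w_+w_->0,\qquad\text{or}\quad w_+w_-\le0\ \text{ and }\ a+\sqrt{-w_+w_-}>0 .
\end{equation}
\end{theorem}

\begin{remark}
In the setting of \cite{Gu} the fields $W_\pm$ are multiples of $\cB$, so \eqref{cond2} reduces to \eqref{cond1}. In general \eqref{cond2} is strictly weaker. In cylindrical coordinates, $2\pi$-periodic in $z$, take
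\[
\mathcal D=\{r<2\},\quad\Omega=\{r<1\},\quad \cB_0=e_z,\quad B_0=r\sin z\,e_\theta,\quad u_0=2B_0 .
\]
At $t=0$ we have $\Delta q=6\sin^2z$ and $q|_\Gamma=\frac12$. By Hopf's lemma, $a<0$ on all of $\Gamma$. Non-collinearity fails on the circles $\sin z=0$, with $\xi=\pm e_\theta$. Since $u_0\cdot n=0$, we have $\pa_t\cB=0$ and $W_\pm=-(2\pm1)\cos z\,e_\theta$ at $t=0$. Hence $w_+w_-=3$ on these circles, and Theorem \ref{thm2} applies. This is consistent with \cite{T16}, because freezing the coefficients discards $W_\pm$.
\end{remark}

\begin{remark}
The theorems concern smooth data; we do not reach the $H^4$ regularity that \cite{Gu} obtains under symmetry. We also do not prove that the non-strict form of \eqref{cond2} is necessary, although \cite{IP,Ho77} suggest that it is.
\end{remark}

\subsection{Strategy of the proof}
We solve \eqref{lag} by the Nash-Moser theorem. The linearized problem splits into transport equations along $Z_\pm$ and an equation on $\Gamma$ governed by
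\[
\cP=\pa_t^2-X^2-Y(t)^2+a|D| .
\]
The time derivative of its energy contains $((\pa_tY)\psi,Y\psi)$, which exceeds the energy by half a derivative. The main point of the paper is that the energy estimate nevertheless holds after one applies $(|D_t|+|D|^{1/2})^{-1/2}$ to both sides.

At spatial frequency $h^{-2}$ we view $\cP$ as a Klein-Gordon operator. Its charge is conserved, but has opposite signs on the two sheets of the characteristic set. We estimate the two charges separately. This requires a cutoff between the sheets with little flux across it. We place the cutoff at zero frequency in a Lorentz frame that depends on $w_\pm$. The flux is then bounded by a high power of the positive part of $w_+w_-$. Where $w_+w_->0$, we control it by a Morawetz-type multiplier and by a symmetrizer built from parabolic cylinder functions.

\section{Preliminary}
\subsection{Notation}
We write $D=-i\pa$, and $\|\cdot\|_s$ for the norm of $H^s$ in space. On $\Gamma$ and on $\T^3$ we put $\Lambda=(1-\Delta)^{1/2}$, for a fixed metric. Let $|\bp|_k$ be one plus the $C^k$ norm of $\bp$ in space-time. The set
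\[
\cO=\{w_+w_->0\}\cup\{w_+w_-\le0,\ m+\sqrt{-w_+w_-}>0\}\subset\R^3_{w_+,w_-,m}
\]
is an open cone. It contains $\{m>0\}$ and is preserved when $m$ increases.

\subsection{Tame operators}
We extend $\eta-\mathrm{id}$ and $X$ to $\T^3$ by a fixed extension operator, with support away from the wall, and we identify Eulerian quantities with their pull-backs by $\eta$. A family of operators $R(t)$ depending on $\bp$ is \emph{tame of order $d$} if for every large $\sigma$ there is $n_0$ such that
\begin{equation}\label{tame}
\|(\pa_t^jR)U\|_{s-d}\le C_{s,j}\big(|\bp|_{j+n_0}\|U\|_s+|\bp|_{s+j+n_0}\|U\|_\sigma\big),\qquad s\ge\sigma,\ j\ge0,
\end{equation}
as long as $|\bp|_{n_0}$ stays bounded. By interpolation, compositions of tame operators are tame. The number $n_0$ may increase from line to line, but never depends on $s$ or $j$.

\begin{lemma}\label{ell}
$(i)$ Differential operators with coefficients built from $\bp$, traces, and the solution operators of the Dirichlet, Neumann and mixed problems for $\Delta$ and $\Delta-1$ are tame of their usual orders. For those acting in $\Omega$, commutation with $Z_\pm$ does not raise the order. The maps $\bp\mapsto\cB,q,\Phi$ are smooth and tame in the sense of \cite{Ham}.

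$(ii)$ Pseudodifferential operators with symbols built from these coefficients are tame, as are the remainders in their calculus. If $A$ is such a scalar operator of order one and $s-\sigma\in2\mathbb N$, then $[\Lambda^{s-\sigma},A]$ and $[[\Lambda^{s-\sigma},A],A]$ obey \eqref{tame} with $d=s-\sigma$.

$(iii)$ The Dirichlet-Neumann operators of $\Delta$ and $\Delta-1$ on either side of $\Gamma(t)$ equal $\operatorname{Op}(|\xi|_g)$ up to a tame operator of order zero. Here $g$ is the induced metric.
\end{lemma}
\begin{proof}
These facts are standard; compare \cite[Part II]{Ham} and \cite{Lan}. The estimates in $(i)$ and $(ii)$ follow from the elliptic and Calder\'on-Vaillancourt estimates at a fixed index, by the Leibniz rule and interpolation. Since $Z_\pm$ is tangent to the boundary, its commutator with a solution operator solves the same boundary problem. The data of that problem are the commutators of $Z_\pm$ with the interior and boundary operators, whose orders are not raised.

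For $(iii)$, use boundary charts $(x,x_3)$. Let $\mu(x,\xi)$, $\Re\mu>0$, be the decay rate given by the principal symbol at $x_3=0$. Then $\operatorname{Op}(e^{-x_3\mu})\varphi$ solves the Dirichlet problem up to an interior error that is tame from $H^s(\Gamma)$ to $H^{s-1/2}$. By $(i)$, the correction lies in $H^{s+3/2}$, and its normal derivative lies in $H^s(\Gamma)$.
\end{proof}

We use the Nash-Moser theorem in the following form \cite[II.3.1.1 and III.1.1.1]{Ham}. Let $\mathbf P$ be a smooth tame map from an open subset of a tame Fr\'echet space to a tame Fr\'echet space. Suppose that $D\mathbf P(\bp)$ is invertible for each $\bp$, and that $(\bp,F)\mapsto D\mathbf P(\bp)^{-1}F$ is continuous and tame. Then $\mathbf P$ has smooth local inverses.

\subsection{Weighted spaces}
For $\gamma\ge1$ and $U$ defined on $\R\times\Gamma$ or $\R\times\T^3$, let
\[
\|U\|_{s,\gamma}=\big\|(\gamma^2+D_t^2+\Lambda)^{-1/4}\Lambda^se^{-\gamma t}U\big\|_{L^2}.
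\]
From the definition,
\begin{equation}\label{comp}
\begin{gathered}
\gamma\|U\|_{s,\gamma}\le\|\pa_tU\|_{s,\gamma},\qquad \|e^{-\gamma t}U\|_{L^2H^{s-1}}\le C\|\pa_tU\|_{s,\gamma},\\
\|U\|_{s,\gamma}\le\|e^{-\gamma t}U\|_{L^2H^s}\le\|(\pa_tU,\Lambda^{1/2}U)\|_{s,\gamma}.
\end{gathered}
\end{equation}

\begin{lemma}\label{sum}
Suppose that $R,\pa_tR:H^s\to H^{s'}$ and $R:H^{s-1/4}\to H^{s'-1/4}$ are bounded uniformly in $t$. Then $\|RU\|_{s',\gamma}\le C\|U\|_{s,\gamma}$. If $R$ is tame of order $d$, then
\[
\|RU\|_{s-d,\gamma}\le C_s\big(\|U\|_{s,\gamma}+|\bp|_{s+n_0}\|U\|_{\sigma,\gamma}\big).
\]
The constants do not depend on $\gamma$.
\end{lemma}
\begin{proof}
Let $H^j_\gamma$ be the Sobolev space in time with weight $(\gamma^2+D_t^2)^{j/2}$. Then $\|U\|_{s,\gamma}$ is equivalent to the norm of $e^{-\gamma t}U$ in $H_\gamma^{-1/2}H^s+L^2H^{s-1/4}$. A nearly optimal splitting, independent of $s$, is given by the sign of $\gamma^2+D_t^2-\Lambda$. The action of $R$ on the second summand is clear. For the first, $R^*$ acts on $L^2$ and on $H^1_\gamma$ in time; interpolate and dualize. In the tame case, equip $H^s$ with the norm $\|U\|_s+|\bp|_{s+n_0}\|U\|_\sigma$.
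\end{proof}

\subsection{A Riccati equation}
\begin{lemma}\label{ric}
There is a smooth function $\alpha(k,E)$ on $\R^2$ such that
\[
i\pa_k\alpha-\alpha^2=E-k^2,\qquad\Re\alpha>0,\qquad\Im\alpha(0,E)>0,
\]
and $|\pa_k^j\pa_E^l(\alpha-\sqrt{k^2-E})|\le C_{j,l}\,k^{-1-j-2l}$ for large $k>0$ and $|E|\le k^2/20$.
\end{lemma}
\begin{proof}
The parabolic cylinder function $\mathsf y(k)=U(iE/2,\sqrt2e^{-i\pi/4}k)$ solves $\mathsf y''=(E-k^2)\mathsf y$ and decays in the direction $e^{i\pi/4}$. Put $\alpha=-i\mathsf y'/\mathsf y$. Apply the Liouville-Green theorem \cite[Chapter 6, Theorem 11.1]{Ol} on the rays $k+e^{i\pi/4}\R_+$. Along them the real part of the exponent is monotone, and the error-control function has variation $O(|k|^{-2})$. This gives $\alpha=\sqrt{k^2-E}+O(|k|^{-1})$ for complex $k,E$ with $|k|$ large, $|\arg k|\le1/10$ and $|E|\le|k|^2/10$. Cauchy's inequalities give the derivative bounds.

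For real $k,E$, the quantity $\Im(\bar{\mathsf y}\mathsf y')=|\mathsf y|^2\Re\alpha$ is constant in $k$, hence positive. Finally, the values of $U$ and $U'$ at the origin \cite[\S12.2]{DLMF} give
\[
\alpha(0,E)=2e^{i\pi/4}\,\Gamma(\tfrac34+\tfrac{iE}4)\big/\Gamma(\tfrac14+\tfrac{iE}4),
\]
where $\Gamma$ is Euler's function. By the reflection formula, the argument of this number is $\frac\pi4+\arctan\tanh\frac{\pi E}4\in(0,\frac\pi2)$.
\end{proof}

\section{Linearized system}
Let $\cL$ be the derivative of $\Phi$ with respect to $\eta$ at $\bp$, which need not be a solution. Let $\mathcal H$ be the Dirichlet extension for $\Delta-1$ in $\Omega(t)$. The operator $\cN=\pa_n\mathcal H$ is invertible. Put
\[
\pi\zeta=\zeta\cdot n|_\Gamma,\qquad \cS=\nabla\mathcal H\cN^{-1},\qquad \cM=\operatorname{Op}(a|\xi|_g).
\]
Then $\pi$ and $\cS$ are tame of orders $\frac12$ and $-\frac12$, and $\pi\cS=I$.

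\begin{proposition}\label{lin}
There are tame operators $R_0,R_1,R_2$ of order zero such that
\[
\cL\zeta=Z_+Z_-\zeta+\cS\mathcal A\pi\zeta+R_2(\zeta,Z_+\zeta,Z_-\zeta),\qquad \mathcal A=-Y^2+\cM+R_1Y+R_0 .
\]
\end{proposition}
\begin{proof}
Primes denote Eulerian variations, and $\psi=\pi\zeta$. We have
\[
\cL\zeta=Z_+Z_-\zeta+\zeta\cdot\nabla\nabla q+\nabla q',\qquad z_\pm'=Z_\pm\zeta-\zeta\cdot\nabla z_\pm .
\]
Varying \eqref{press} gives $\Delta q'=-\tr(\nabla z_+'\nabla z_-+\nabla z_+\nabla z_-')$ and $q'|_\Gamma=a\psi+\cB\cdot\cB'=:\mathcal G\psi$. Varying \eqref{flux} gives
\[
\int_{\Omega_v(t)}\cB'\cdot A=\int_{\Gamma(t)}\psi\,\cB\cdot A\quad\text{for every curl-free }A .
\]
Hence $\cB'=\nabla\varphi+\cB''$. Here $\cB''$ lies in the finite-dimensional space of tangent harmonic fields and is a tame smoothing function of $\psi$. The function $\varphi$ is harmonic, satisfies the Neumann condition on the wall, and
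\[
\cN_v\varphi=-(Y+\Div_gY)\psi\quad\text{on }\Gamma,
\]
where $\cN_v$ is the nonnegative Dirichlet-Neumann operator of the vacuum. So $\psi\mapsto\varphi|_\Gamma$ has order zero and $\mathcal G$ has order one. By Lemma \ref{ell}, $\cN Y-Y\cN_v$ has order one. Therefore $\mathcal A:=\cN\mathcal G$ has the stated form.

Now $\nabla\mathcal H\mathcal G\psi=\cS\mathcal A\psi$. The difference $q'-\mathcal H\mathcal G\psi$ vanishes on $\Gamma$, and its Laplacian is a tame operator of order one applied to $(\zeta,Z_\pm\zeta)$. Its gradient can thus be included in $R_2$.
\end{proof}

Write $\zeta=\zeta_0+\cS\psi$ with $\pi\zeta_0=0$. For a source $F$, put
\[
F_1=F-R_2(\zeta,Z_+\zeta,Z_-\zeta)-[Z_+Z_-,\cS]\psi,\qquad F_2=\pi F_1+[Z_+Z_-,\pi]\zeta_0 .
\]
The equation $\cL\zeta=F$ reads $Z_+Z_-\zeta_0+\cS(Z_+Z_-+\mathcal A)\psi=F_1$. Applying $\pi$, we obtain
\begin{equation}\label{split}
Z_+Z_-\zeta_0=F_1-\cS F_2,\qquad (Z_+Z_-+\mathcal A)\psi=F_2 .
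\end{equation}
Conversely, \eqref{split} implies $Z_+Z_-(\pi\zeta_0)=0$. So a solution of \eqref{split} with zero Cauchy data has $\pi\zeta_0=0$ and solves $\cL\zeta=F$.

We extend the right side of the first equation to $\T^3$ and solve for $\zeta_0$ there. This does not change $\zeta_0$ in $\Omega$, since $X$ is tangent to $\Gamma$. Let $U=(\zeta_0,\psi)$, measured at index $s$ in $H^s(\T^3)\times H^{s-1/2}(\Gamma)$. Set
\[
\cP=\pa_t^2-X^2-Y^2+\cM,\quad \D\psi=(\pa_t,X,Y,\Lambda^{1/2})\psi,\quad \D U=(\pa_t\zeta_0,X\zeta_0,\zeta_0,\D\psi).
\]
By Lemma \ref{ell}$(i)$, the system takes the form
\begin{equation}\label{sys}
\mathbb PU:=(Z_+Z_-\zeta_0,\ \cP\psi)=R\,\D U+R'F,\qquad R,R'\text{ tame of order zero}.
\end{equation}

\section{A priori estimates for the model operator}\label{model}
This section has its own notation. Functions depend on $(t,y,x)\in\R\times\R\times\R^2$. Symbols depend on $\theta=(\theta_+,\theta_-)$ and $z=(t,y,x,\xi)$. We denote by $F^w$ the Weyl quantization in which $\theta_\pm$ stands for $h(D_t\pm D_y)$ and $\xi$ for $h^2D_x$, where $0<h\le1$.

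Let $\phi(z)$ and $m(z)$ be real and bounded with all their derivatives, and put $w_\pm=-(\pa_t\pm\pa_y)\phi$. Assume that $(w_+,w_-,m)$ takes its values in a compact set $\mathcal K\subset\cO$. All estimates below depend on $\phi,m$ only through $\mathcal K$ and bounds on a fixed finite number of derivatives. Define
\begin{gather*}
\cP_h=\pa_t^2-\pa_y^2+h^{-4}(\phi^w)^2+h^{-2}m^w,\qquad \D_h=(\pa_t,\pa_y,h^{-2}\phi^w,h^{-1}),\\
\|u\|_{(h,\gamma)}=\|(\gamma+h^{-1}+iD_t)^{-1/2}e^{-\gamma t}u\|,
\end{gather*}
where $\|\cdot\|$ is the $L^2$ norm.

\begin{proposition}\label{modelest}
For every $\delta>0$ there is $\gamma_0$ such that
\[
\|\D_hu\|_{(h,\gamma)}\le\delta\|\cP_hu\|_{(h,\gamma)}
\]
for $\gamma\ge\gamma_0$, $0<h\le1$, and all Schwartz functions $u$ with compact support in $t$.
\end{proposition}

Put
\[
\tau=\tfrac12(\theta_++\theta_-),\quad\omega=(1+|\theta|^2)^{1/2},\quad V=m-\theta_+\theta_-,\quad\nu=\gamma h,\quad\sY=h^{-1}\phi^w,
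\]
so that
\[
P:=h^2e^{-\gamma t}\cP_he^{\gamma t}=\sY^2+V^w+2i\nu\tau+\nu^2 .
\]
Write $|u|_j=\|\omega^ju\|$, $v=\sY u$, $\av F_u=(F^wu,u)$ and $\av F_v=(F^wv,v)$. The main step is the following lemma.

\begin{lemma}\label{key}
For every $M$ there is $C_M$ with the following property. If $\gamma\ge1$, $h\le h_0(\gamma,M)$, and $u$ is a Schwartz function with $|u|_{1/2}\le1$ and $|Pu|_{-1/2}\le Mh$, then $\gamma|u|_{1/2}^2\le C_M$.
\end{lemma}

In its proof, $o(\cdot)$ refers to $h\to0$ with $\gamma$ fixed. The constants in $O(\cdot)$ are independent of $\gamma$ once $h\le h_0(\gamma,M)$. We must show that $\nu|u|_{1/2}^2=O(h)$.

\subsection{Calculus and localization}
Let $\eps=h^{1/200}$. We write $F\in S^j$ if the derivatives of $F$ are $O(\omega^j)$, and $F\in\tilde S^j$ if those of order $l$ are $O(\eps^{-10-3l}\omega^j)$. Only finitely many derivatives matter. Our quantization is the usual semiclassical one, applied to a symbol evaluated at $\xi=h\xi'$. We use the following consequences of the Weyl calculus; see \cite[Chapter 4]{Zw} and \cite[\S18.5--18.6]{Ho}.
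\begin{itemize}
\item Modulo $h^{3/2}$ times an operator of the same order, for symbols in $\tilde S$,
\[
i[\sY,F^w]=(HF)^w,\qquad H=H_0+h\{\phi,\cdot\}_{x,\xi},\qquad H_0=w_+\pa_{\theta_+}+w_-\pa_{\theta_-}.
\]
To the same accuracy, $\frac12(F^wG^w+G^wF^w)=(FG)^w$ and $F^wG^wF^w=(F^2G)^w$.
\item A general product equals the quantized product up to $O(h)$ in $S$ and $o(1)$ in $\tilde S$. In all remainders $V$ counts as a symbol of order one, since only its derivatives occur.
\item A symbol $F\in\tilde S^0$ has operator norm at most $\sup|F|+o(1)$ in each $|\cdot|_j$.
\item If $0\le F\in\tilde S^1$, then $\av F_u\ge-Ch^{3/2}|u|_{1/2}^2$ (Fefferman-Phong). Nonnegative matrix symbols in $S$ satisfy the same bound with $h$ in place of $h^{3/2}$ (sharp G\aa rding).
\end{itemize}
For real $\ell$ we have
\begin{equation}\label{dbl}
\Re(\sY^2u,\ell^wu)=\av\ell_v+\tfrac12([\sY,[\sY,\ell^w]]u,u).
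\end{equation}
Take $\ell=(1+\tau^2)^{-1/2}$ and use $-\theta_+\theta_-=\frac12|\theta|^2-2\tau^2$. For small $h$ we get
\begin{equation}\label{vest}
\|(1+\tau^2)^{-1/4}(\omega u,v)\|^2\le C\big(|u|_{1/2}^2+|Pu|_{-1/2}|u|_{1/2}\big),
\end{equation}
with $C$ depending only on $\mathcal K$. In particular $|v|_{-1/2}^2\le C|u|_{1/2}^2+O(h)$.

Take a finite partition of unity on $\mathcal K$ and compose it with $(w_+,w_-,m)(z)$. The commutator of $P$ with each of its quantized members, applied to $u$, is $O(h)$ in $|\cdot|_{-1/2}$. So we may assume that $u$ is microlocalized where $(w_+,w_-,m)$ lies in a small neighborhood of one point of $\mathcal K$. Symbols need only be defined, and inequalities between them need only hold, over that neighborhood. We multiply them by a cutoff in $z$ without further mention; the errors are $o(h)$. There are three cases, according to the center of the neighborhood:
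\[
\text{(I) }w_+w_-<0,\ \ m+\sqrt{-w_+w_-}>0;\qquad\text{(II) }w_+w_-=0,\ \ m>0;\qquad\text{(III) }w_+w_->0 .
\]
The positive constants $c,C_0$ may depend on the center, but not on the size of the neighborhood. Put
\[
\kappa=\max(w_+w_-,0)^{1/2}.
\]
Then $\kappa=0$ in case (I) and $\kappa\ge c$ in case (III). In case (II), $\kappa$ is as small as we wish.

\subsection{A variable Lorentz frame}
Let $\tilde w_\pm=(w_\pm^2+\eps^2)^{1/2}$ and $\lambda=(\tilde w_-/\tilde w_+)^{1/2}$. Define
\begin{equation}\label{boost}
k=\frac{\lambda\theta_++\lambda^{-1}\theta_-}2,\quad p=\frac{\lambda\theta_+-\lambda^{-1}\theta_-}2,\quad
\mathsf c=\frac{\lambda+\lambda^{-1}}2,\quad\mathsf t=\frac{\lambda^{-1}-\lambda}{\lambda^{-1}+\lambda}.
\end{equation}
Then $V=m+p^2-k^2$, $\tau=\mathsf c(k+\mathsf tp)$, and
\begin{equation}\label{alg}
2k\tau+\mathsf cV=\tfrac12(\lambda\theta_+^2+\lambda^{-1}\theta_-^2)+\mathsf cm
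=\mathsf c\big[(1-\mathsf t^2)k^2+(p+\mathsf tk)^2+m\big].
\end{equation}
Set $r=(1+\eps^2|\theta|^2)^{1/2}$, $K=k/r$ and $G=1+k^2+p^2$. We have $\lambda^{\pm2}\ge c\max(\eps,\kappa^2)$, and each $z$-derivative of $\lambda$ costs at most $\eps^{-1}$. Hence $K$, and any function of $K$ that is bounded with all derivatives, lies in $\tilde S^0$. Moreover
\begin{equation}\label{sizes}
\eps\omega\le r\le\omega,\qquad r^2+\kappa^2\omega^2\le C_0G .
\end{equation}
In cases (I) and (III), $\lambda^{\pm1}$ are bounded with their derivatives, and $G$ is comparable to $\omega^2$.

The reason for this choice of frame is the identity
\[
2H_0k=(\tilde w_+\tilde w_-)^{1/2}\,(w_+/\tilde w_++w_-/\tilde w_-).
\]
If $w_+w_-\ge0$, the first factor is at most $\kappa+C_0\eps^{1/2}$. If $w_+w_-<0$, the second is at most $\eps/\min\tilde w_\pm$ in modulus. So $|H_0k|\le C_0(\kappa+\eps^{1/2})$ always. Also $H_0^2k=0$, $|Hr|+|H^2r|\le C_0\eps$, and $H-H_0$ carries a factor $h=\eps^{200}$. It follows that
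\begin{equation}\label{HK}
|HK|\le C_0(\kappa+\eps^{1/2})(1+|K|),\qquad|H^2K|\le C_0\eps(1+|K|).
\end{equation}

In case (I) we use the commutator gain that underlies Melin's inequality \cite{Me}. Let $\beta=\pm(p+\mathsf tk)$, with the sign for which $H\beta=\sqrt{-w_+w_-}+O(\eps^{1/2}+h\omega)$. Fix $\vartheta\in(0,1)$ with $m+\vartheta\sqrt{-w_+w_-}\ge c$. In the other cases let $\beta=\vartheta=0$. Put $\tilde V=V+\vartheta(H\beta-\beta^2)$. By \eqref{alg},
\begin{equation}\label{lower}
2k\tau+\mathsf c\tilde V\ge c\,\omega^2\quad\text{in case (I)},\qquad
2k\tau+\mathsf c\tilde V\ge c(\mathsf c+|k|+\omega)\quad\text{in case (II)}.
\end{equation}
For the second inequality, pair each of $\lambda\theta_+^2$, $\lambda^{-1}\theta_-^2$ with each of $\lambda m$, $\lambda^{-1}m$ in the arithmetic-geometric mean inequality.

\begin{lemma}\label{real}
For real $\ell\in\tilde S^{-1}$,
\begin{equation}\label{realid}
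\av\ell_v+\av{\ell V-\tfrac12H^2\ell}_u=\Re(Pu,\ell^wu)+o(h).
\end{equation}
If $\ell=F^2$ with real $F\in\tilde S^{-1/2}$, and $\cE(\ell):=\ell\tilde V-\frac12H^2\ell+\vartheta\beta H\ell$, then
\begin{equation}\label{realineq}
(1-\vartheta)\|F^wv\|^2+\av{\cE(\ell)}_u\le\Re(Pu,\ell^wu)+o(h).
\end{equation}
The right sides are $o(1)$. They are $O(h)$ if $|\ell|\le1$.
\end{lemma}
\begin{proof}
The identity follows from \eqref{dbl}; the term $2i\nu\tau$ contributes only $\nu$ times a commutator. Next, up to $o(h)$,
\[
\av{H(\ell\beta)}_u\le2|((\ell\beta)^wu,v)|\le2\|\beta^wF^wu\|\,\|F^wv\|\le\av{\ell\beta^2}_u+\av\ell_v ,
\]
and $\av\ell_v=\|F^wv\|^2$. Add $\vartheta$ times this inequality to \eqref{realid}.
\end{proof}

\subsection{Estimate of the charge}
Fix a small $c_0>0$ and a large integer $N\ge400$. Let $\chi$ be smooth, odd and nondecreasing, with $\chi'(0)>0$ and $\chi=1$ on $[c_0/2,\infty)$. Our multiplier is $f=\chi(K)$.

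\begin{lemma}\label{fluxlem}
In all three cases, $\nu\av{\tau f}_u\le C_0\av{\kappa^{2N-4}\omega^{-4}}_u+O(h)$.
\end{lemma}
\begin{proof}
Expanding $2\Im(Pu,f^wu)=O(h)$ gives
\begin{equation}\label{charge}
4\nu\av{\tau f}_u+2\Re((Hf)^wu,v)+h\av{\{V,f\}}_u=O(h),
\end{equation}
where $\{V,f\}\in\tilde S^1$ is the semiclassical Poisson bracket. Let $\Psi=\Psi(K)$ be a cutoff with values in $[0,1]$, equal to $1$ for $|K|\le c_0/2$ and supported in $|K|\le c_0$. Put $F=\Psi^Nr^{-1/2}$ and $\ell=F^2$. Then $Hf=F^2b_1$ and $h\{V,f\}=F^2b_2$, where $b_1=rHf$ and $b_2=hr\{V,f\}$. By \eqref{sizes} and \eqref{HK}, $|b_1|\le C_0r$ and $|b_2|\le r^2$. Replacing $(F^2b_j)^w$ by $F^wb_j^wF^w$ in \eqref{charge}, we find
\begin{equation}\label{wall}
\nu\av{\tau f}_u\le C_0\big(\|F^wv\|^2+\av{\ell r^2}_u\big)+O(h).
\end{equation}

For $|K|\le c_0$ and $c_0$ small, we have $\tilde V\ge cG$ in case (I) by \eqref{lower}. In case (II) the same bound follows from $V=m+p^2-k^2$ and $k^2\le c_0^2C_0G$. In case (III) this argument gives $\tilde V\ge cG-C_0\kappa^2$. By \eqref{HK},
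\[
|H\ell|\le C_0(\kappa+\eps^{1/2})\Psi^{2N-1}/r,\qquad|H^2\ell|\le C_0(\kappa^2+\eps)\Psi^{2N-2}/r .
\]
Since $\beta^2\le C_0G$, Young's inequality and \eqref{sizes} give, with changing constants,
\begin{align*}
\cE(\ell)&\ge r^{-1}\big(c\Psi^{2N}G-C_0(\kappa^2+\eps)\Psi^{2N-2}\big)\\
&\ge c\,\ell G-C_0(\kappa^2+\eps)^NG^{1-N}
\ge c\,\ell r^2-C_0(\kappa^{2N-4}\omega^{-4}+h^2).
\end{align*}
For large $N$, the function $\kappa^{2N-4}$ has as many derivatives as the calculus requires. The Fefferman-Phong inequality and \eqref{realineq} now bound the right side of \eqref{wall} as claimed.
\end{proof}

\begin{lemma}\label{poslem}
In cases $(\mathrm I)$ and $(\mathrm{II})$, $|u|_{1/2}^2\le C_0\av{\tau f}_u+o(1)$. In case $(\mathrm{III})$ the same holds with $C_0\|u\|^2$ added on the right.
\end{lemma}
\begin{proof}
By \eqref{realineq}, $\av{\cE(\ell)}_u\le o(1)$ for each $\ell$ used below. First take
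\[
\ell_1=\frac{\mathsf cf}{2k}=\frac{\mathsf c}{2r}\,\frac{\chi(K)}K .
\]
The function $\chi(K)/K$ is a positive elliptic symbol of order $-1$ in $K$. So \eqref{HK} gives $|H^j\ell_1|\le C_0(\kappa+\eps^{1/2})^j\ell_1$ for $j=1,2$. Hence
\[
\tau f+\cE(\ell_1)\ge\frac f{2k}\Big(2k\tau+\mathsf c\tilde V-C_0\mathsf c\big(\kappa^2+\eps+\eps^{1/2}|\beta|\big)\Big),\qquad\frac fk\ge\frac c{|k|+r}.
\]
By \eqref{lower}, the right side is at least $c\,\omega$ in case (I), which proves the lemma in that case. In case (II) it is at least $c$, so that
\begin{equation}\label{L2}
\|u\|^2\le C_0\av{\tau f}_u+o(1).
\end{equation}

Next let $b=1-\chi(K)\chi(\tau/\omega)$. Considering $b\le\frac12$ and $b\ge\frac12$ separately, we see that $\tau f+8\omega b^2\ge c\,\omega$. On the support of $b$, one of the inequalities $|K|\le c_0$, $|\tau|\le c_0\omega$, $k\tau\le0$ holds. Each implies $V\ge cr^2$ in case (II), and $V\ge c\,\omega^2-C_0$ in case (III). For the first this was shown above. For the second use $V=m+\frac12|\theta|^2-2\tau^2$, and for the third use \eqref{alg}.

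In case (II) take $\ell_2=\omega b^2/r^2$. Then $|H^2\ell_2|\le C_0(\kappa^2+\eps+\omega^{-2})\omega$. In case (III) take $\ell_2=b^2/\omega$, so that $|H^2\ell_2|\le C_0$. In both cases, for a suitable constant $C_1$,
\[
\tau f+C_1\cE(\ell_2)\ge c\,\omega-C_0;
\]
in case (II) this uses the smallness of $\kappa$. Together with \eqref{L2}, this proves the lemma.
\end{proof}

\subsection{Estimates where $w_+w_->0$}
Consider a Hermitian form $Q$ in $(u,v)$ whose matrix $S$ has entries $S_{11}\in S^1$, $S_{12}\in S^0$, $S_{22}\in S^{-1}$. Let $\dot Q$, with matrix $\dot S$, be its derivative along the system
\begin{equation}\label{ode}
H_0u=iv,\qquad H_0v=-iVu .
\end{equation}
Thus $\dot S=H_0S+i(SA-A^*S)$, where $A=\big(\begin{smallmatrix}0&1\\-V&0\end{smallmatrix}\big)$. The actual pair $\mathbf u=(u,v)$ satisfies $\sY\mathbf u=A^w\mathbf u+(0,Pu-2i\nu\tau u-\nu^2u)$. Expanding $(i[\sY,S^w]\mathbf u,\mathbf u)$ therefore gives
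\begin{equation}\label{sym}
(\dot S^w\mathbf u,\mathbf u)+4\nu\Re\big(\tau u,(S^w\mathbf u)_2\big)=O(h).
\end{equation}
For the forms used below, $\dot S$ has the same orders as $S$. So the sharp G\aa rding inequality applies to it with error $O(h)$.

In this subsection we define $k,p$ by \eqref{boost} with $\lambda=(w_-/w_+)^{1/2}$. Then $H_0=\mu\pa_k$ in the coordinates $(k,p)$, where $\mu=\pm\kappa$ has the sign of $w_+$.

\begin{lemma}\label{compact}
In case $(\mathrm{III})$ we have $\|u\|=o(1)$, and $\av F_u=O(h)$ for every $F\in C_c^\infty(\R^2_\theta)$.
\end{lemma}
\begin{proof}
Changing the sign of $\phi$ if necessary, assume $\mu=\kappa$. We now write $\alpha(k)$ for $\kappa^{1/2}\alpha(\kappa^{-1/2}k,\kappa^{-1}(m+p^2))$, with the function of Lemma \ref{ric}, and $\alpha_1=\Re\alpha$. Then $iH_0\alpha-\alpha^2=V$. The forms
\[
I_+=\frac{|v+\overline{\alpha(k)}\,u|^2}{\alpha_1(k)},\qquad I_-=\frac{|v+\alpha(-k)u|^2}{\alpha_1(-k)}
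\]
are conserved by \eqref{ode}. Indeed, they are multiples of the squared moduli of the Wronskians of $u$ with the solutions $\overline{\mathsf y(k)}$ and $\mathsf y(-k)$. Their sum is positive definite at $k=0$, because $\alpha(0)\notin\R$. Hence it is positive definite everywhere.

Let $\mathcal C$ be a compact set of values of $\theta$. Put
\[
\Xi(k,p)=\chi_+\Big(\frac{k+L}{10\sqrt{1+p^2}}\Big),
\]
where $\chi_+$ is smooth, nondecreasing, zero on $(-\infty,1]$ and eventually constant. Choose $L$ and $\chi_+$ so that $(\pa_k\Xi)(\pm k,p)>0$ on $\mathcal C$. Then $\Xi$ is a classical symbol of order zero. By Lemma \ref{ric}, the form
\[
Q=\Xi(k,p)I_+-\Xi(-k,p)I_-
\]
has the required orders. Its derivative $\dot Q=\kappa(\pa_k\Xi)(k,p)I_++\kappa(\pa_k\Xi)(-k,p)I_-$ is nonnegative, and is positive definite on $\mathcal C$.

As a first consequence of \eqref{sym}, $\av F_u$ and $\av F_v$ are $O(\nu)=o(1)$ for all $F\in C_c^\infty(\R^2_\theta)$. Since $|u|_{1/2}$ is bounded, $\|u\|=o(1)$.

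It remains to show that $\Re(\tau u,(S^w\mathbf u)_2)\ge-o(1)$. Up to $O(h)$, the contribution of $\Xi I_+$ is the quantization of
\[
\tau\Xi\Big(|u|^2+\frac{\Re(\bar uv)}{\alpha_1}\Big)=\ell\,|v+\alpha_1u|^2+\ell\big(\alpha_1^2|u|^2-|v|^2\big),\qquad\ell=\frac{\tau\Xi}{2\alpha_1^2}\in S^{-1}.
\]
On the support of $\Xi$ we have $k>|p|$, and hence $\tau>0$, outside a compact set. So the first term contributes at least $-o(1)$. By \eqref{realid}, the second contributes $\av{\ell(\alpha_1^2+V)-\frac12H^2\ell}_u+o(1)$. This is $o(1)$, because $\alpha_1^2+V$ has order zero on the support of $\Xi$. The contribution of $I_-$ is treated in the same way, with $\tau<0$. Now \eqref{sym} gives $(\dot S^w\mathbf u,\mathbf u)\le O(h)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{mor}
In cases $(\mathrm{II})$ and $(\mathrm{III})$, $\av{\kappa^N\omega^{-2}}_u\le C_0\nu|u|_{1/2}^2+O(h)$.
\end{lemma}
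\begin{proof}
Fix $L\ge1+2\sup|m|$. Where $w_+w_->0$, set
\begin{gather*}
d=p^2+L,\qquad\rho=k^2+d,\qquad g=\frac{\mu k}\rho,\qquad\ell=\frac{\kappa^2(2d+k^2)}{2\rho^2},\\
Q=g\big(|v|^2-V|u|^2\big)+2\ell\Re(iv\bar u)-(H_0\ell)|u|^2 .
\end{gather*}
Differentiating along \eqref{ode}, we get
\begin{align*}
\dot Q&=(H_0g+2\ell)|v|^2+\big((2\ell-H_0g)V-gH_0V-H_0^2\ell\big)|u|^2\\
&=\frac{\kappa^2}{\rho^2}\Big(3d\,|v|^2+\big[d(p^2+m)+k^2(3p^2+L+2m)+O(\kappa^2)\big]|u|^2\Big).
\end{align*}
In case (II) the square bracket is at least $c\rho$, since $m\ge c$ and $\kappa$ is small. In case (III) this holds outside a compact set of values of $\theta$. As $c\kappa^2\omega^2\le\rho\le C_0\kappa^{-2}\omega^2$, we obtain $\dot Q\ge c\kappa^4\omega^{-2}|u|^2$ in these regions.

Since $|w_\pm|\ge c\kappa^2$, each seminorm of $Q$ and $\dot Q$ is bounded by a power of $1/\kappa$. Thus, for large $N$, the form $\kappa^{N-4}Q$ extended by zero is smooth enough for \eqref{sym}. Its derivative is $\kappa^{N-4}\dot Q$. By \eqref{vest}, the second term of \eqref{sym} is at most $C_0\nu|u|_{1/2}^2+O(h)$ in modulus. Apply the sharp G\aa rding inequality, and in case (III) use Lemma \ref{compact} on the compact set.
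\end{proof}

\subsection{Synthesis}
\begin{proof}[Proof of Lemma \ref{key}]
Lemmas \ref{fluxlem}, \ref{poslem} and \ref{compact} give in all cases
\[
\nu|u|_{1/2}^2\le C_0\av{\kappa^{2N-4}\omega^{-4}}_u+O(h).
\]
In case (I), $\kappa=0$ and we are done. In the other cases let $\delta>0$. In case (II) we have $\kappa^{2N-4}\omega^{-4}\le\delta\kappa^N\omega^{-2}$ if the neighborhood is small enough. In case (III) this holds outside a compact set of values of $\theta$, which contributes $O(h)$ by Lemma \ref{compact}. By Lemma \ref{mor}, the right side is at most $C_0\delta\nu|u|_{1/2}^2+O(h)$. Choose $C_0\delta<\frac12$ and sum over the partition of unity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{modelest}]
Take $M$ large and $\gamma=\gamma_1>C_M$. By Lemma \ref{key} and homogeneity, $Mh|u|_{1/2}\le|Pu|_{-1/2}$ for $h\le h_0$. With \eqref{vest}, this gives the estimate of the proposition for $\gamma=\gamma_1$, $h\le h_0$ and $e^{-\gamma_1t}u$ Schwartz, with constant $C(M^{-1}+h_0)\le\delta$.

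To pass to larger $\gamma$ we prove causality. Deform $m$ linearly to a large positive constant, and then deform $\phi$ linearly to zero. The triple $(w_+,w_-,m)$ stays in a compact subset of $\cO$, so we may choose $\gamma_1,h_0$ to work along the whole path. Fix $h\le h_0$. Along the path, $\cP_h$ is a bounded perturbation of $\pa_t^2-\pa_y^2$ that is local in $t$, and it is uniformly bounded below on $e^{\gamma_1t}L^2$. At the end of the path it is a Klein-Gordon operator with constant coefficients, whose inverse on this space is the retarded one. Finitely many Neumann series show that the original $\cP_h$ is invertible, and that its inverse preserves vanishing on each half-line $t<T$.

The operators $J^{\pm1}$, where $J=(\pa_t+h^{-1})^{-1/2}$, have the same property. So does $\mathcal T=J\D_h\cP_h^{-1}J^{-1}$, which has norm at most $\delta$ on $e^{\gamma_1t}L^2$. Therefore
\[
\int_{-\infty}^Te^{-2\gamma_1t}\|\mathcal Tg(t)\|^2\,dt\le\delta^2\int_{-\infty}^Te^{-2\gamma_1t}\|g(t)\|^2\,dt\quad\text{for all }T .
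\]
Multiply by $e^{-2(\gamma-\gamma_1)T}$, integrate in $T$, and take $g=J\cP_hu$. This proves the estimate for all $\gamma>\gamma_1$ and $h\le h_0$.

For $h\ge h_0$, the Fourier transform gives $\gamma\|\D_hu\|_{(h,\gamma)}\le C\|(\pa_t^2-\pa_y^2)u\|_{(h,\gamma)}$. The other terms of $\cP_h$ are then bounded operators and are absorbed for large $\gamma$.
\end{proof}

\section{A priori estimates for the linearized system}
\subsection{The interface equation}
\begin{proposition}\label{bdry}
Let $\cP=\pa_t^2-X^2-Y(t)^2+\cM(t)$ on $\R\times\Gamma$, where $\cM$ has order one and real homogeneous principal symbol $m$. Suppose that the coefficients are independent of $t$ for large $|t|$, and that
\begin{equation}\label{cond3}
\big([Z_+,Y]\cdot\xi,\ [Z_-,Y]\cdot\xi,\ m\big)\in\cO\quad\text{whenever }\xi\ne0,\ X\cdot\xi=Y\cdot\xi=0 .
\end{equation}
Then for all $s\in\R$ and $\delta>0$ there is $\gamma_0$ such that
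\begin{equation}\label{best}
\|\D\psi\|_{s,\gamma}\le\delta\|\cP\psi\|_{s,\gamma},\qquad\gamma\ge\gamma_0,\quad\psi\in C_c^\infty(\R\times\Gamma).
\end{equation}
For fixed $s$, this holds uniformly on a neighborhood of the coefficients that is defined by finitely many derivatives and is independent of $\delta$.
\end{proposition}
\begin{proof}
Since $\delta$ is arbitrary, we may change $\cP\psi$ by terms bounded by $C\|\D\psi\|_{s,\gamma}$. By \eqref{comp}, we may also change $\D\psi$ by terms bounded by $C\|\psi\|_{s,\gamma}$. For any $A$ we have $[A,Y^2]=2[A,Y]Y-[[A,Y],Y]$, and likewise for $X$. So, by Lemma \ref{sum}, commutators with scalar pseudodifferential operators are errors of this kind. We may thus take $s=0$, and assume that $\psi$ is supported in a small coordinate ball.

We may also add $-L\Lambda^{-1}(X^2+Y^2)$ to $\cM$. This increases $m$ by $L((X\cdot\xi)^2+(Y\cdot\xi)^2)/|\xi|$. For large $L$, compactness shows that the triple in \eqref{cond3} then lies in a compact subset of $\cO$ for \emph{all} unit covectors. This property is stable under small perturbations of the coefficients.

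In the chart, take a Littlewood-Paley decomposition $\psi=\sum_j\psi_j$ in $x$, and put $h^2=2^{-j}$. The commutators are square summable, by Lemma \ref{sum} for $\ell^2$-valued operators. On the $j$th block, $\|\cdot\|_{0,\gamma}$ is equivalent to $\|\cdot\|_{(h,\gamma)}$. Define
\[
u(t,y,x)=\varrho(y)\,\psi_j(t,e^{yX}x),
\]
where $\varrho\not\equiv0$ is a cutoff with small support. Under this substitution, $X$ becomes $\pa_y$, up to terms in $\varrho'$ and $\varrho''$ of the allowed kind. The operators $Y$ and $\cM$ become their pull-backs $Y_y$ and $\cM_y$, and $(\pa_t\pm\pa_y)Y_y$ is the pull-back of $[Z_\pm,Y]$.

Up to an error bounded by a high power of $h$ times $\|\psi\|_{0,\gamma}$, the function $u$ is microlocalized in a fixed compact set of points $(y,x,\xi)$ with $\xi\neq0$, where $\xi$ stands for $h^2D_x$. Choose cutoffs $\chi_0$ and $\chi_1$, supported in a slightly larger set, with $\chi_0=1$ near this set and $\chi_1=1$ near $\operatorname{supp}\chi_0$. Apply Proposition \ref{modelest} with the symbols
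\[
\phi=\chi_1\,Y_y\cdot\xi\qquad\text{and}\qquad\chi_1m_y+L'(1-\chi_0),
\]
where $m_y$ is the principal symbol of $\cM_y$ and $L'$ is large. Its hypothesis holds on $\operatorname{supp}\chi_0$ by the second paragraph, and elsewhere because the second symbol is positive. On $u$, the operator $Y_y$ equals $ih^{-2}\phi^w$ up to a bounded operator, and $\cP_h$ agrees with the transformed $\cP$ up to errors of the allowed kind. Summing the squares of these estimates over $j$ gives \eqref{best}.
\end{proof}

\subsection{Solvability and tame estimates}
Suppose that $\bar\bp$ is smooth on $[-T,2T]$, with $\bar\eta$ near the identity, and satisfies \eqref{cond3} there with $m=a|\xi|_g$.

\begin{proposition}\label{linsolve}
There are $n_0$, $\sigma$ and a $C^{n_0}$ neighborhood of $\bar\bp|_{[0,T]}$ with the following property. For every smooth $\bp$ in it and all smooth $\mathbf F=(F,\zeta^0,\zeta^1)$, the problem
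\[
\cL\zeta=F\ \text{ on }[0,T],\qquad(\zeta,\pa_t\zeta)|_{t=0}=(\zeta^0,\zeta^1)
\]
has a unique smooth solution, and
\begin{equation}\label{tameest}
\|\zeta\|_{C^k}\le C_k\big(\|\mathbf F\|_{C^{k+n_0}}+|\bp|_{k+n_0}\|\mathbf F\|_{C^{n_0}}\big).
\end{equation}
If $\zeta$ is smooth on $[0,T']$, $T'\le T$, and has zero Cauchy data, then, uniformly in $T'$,
\begin{equation}\label{causal}
\|(\zeta,\pa_t\zeta)\|_{L^2(0,T';L^2)}\le C\|\cL\zeta\|_{L^2(0,T';H^\sigma)} .
\end{equation}
\end{proposition}
\begin{proof}
Subtract $\zeta^0+t\zeta^1$, and extend the resulting source by zero outside $[0,T]$. Extend $\bp-\bar\bp$ to $[-T,2T]$ by a linear extension operator. Take cutoffs $\chi_0,\chi_1\in C_c^\infty(-T,2T)$ with $\chi_0=1$ near $[0,T]$ and $\chi_1=1$ near $\operatorname{supp}\chi_0$. In \eqref{sys} replace $Y$, $R$, $\cM$ by $\chi_1Y$, $\chi_1R$, $\chi_1\cM+L(1-\chi_0)\Lambda$. For large $L$, Proposition \ref{bdry} applies.

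\emph{Estimates.} Let $A=(\gamma^2+D_t^2+\Lambda)^{-1/4}\Lambda^s$ on $\T^3$. Then $[A,X]A^{-1}$ is bounded uniformly in $\gamma$. So the usual transport estimate gives $\gamma\|g\|_{s,\gamma}\le2\|Z_\pm g\|_{s,\gamma}$ for large $\gamma$. Apply this to $g=Z_\mp\zeta_0$ and use \eqref{best}. For each $s$ and $\delta$, and for large $\gamma$, we get
\begin{equation}\label{diag}
\|\D U\|_{s,\gamma}\le\delta\|\mathbb PU\|_{s,\gamma}.
\end{equation}
Fix a large $\sigma$, and a neighborhood of $\bar\bp$ on which \eqref{diag} is uniform for $s=\sigma$. Apply this case to $\Lambda^{s-\sigma}U$, with $s-\sigma\in2\mathbb N$. For a solution of \eqref{sys}, Lemmas \ref{ell}$(ii)$ and \ref{sum} give
\[
\|\D U\|_{s,\gamma}\le\delta\|R'F\|_{s,\gamma}+C_s(\delta+\gamma^{-1})\big(\|\D U\|_{s,\gamma}+|\bp|_{s+n_0}\|\D U\|_{\sigma,\gamma}\big).
\]
We absorb, first for $s=\sigma$ and then in general. For $\gamma\ge\gamma_s$, with $\gamma_s$ independent of $\bp$, this yields
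\begin{equation}\label{high}
\|\D U\|_{s,\gamma}\le C_s\big(\|e^{-\gamma t}F\|_{L^2H^s}+|\bp|_{s+n_0}\|e^{-\gamma t}F\|_{L^2H^\sigma}\big).
\end{equation}

\emph{Existence.} Let $\mathscr C$ be the class of functions that vanish for $t<0$ and, for each $s$, lie in $e^{\gamma t}L^2H^s$ for large $\gamma$. We first solve $\cP\psi=g$ for $g\in\mathscr C$. After time reversal, the adjoint of $\cP$ satisfies the hypotheses of Proposition \ref{bdry}, up to errors of the allowed kind. By \eqref{comp} and the Hahn-Banach theorem, there is a solution $\psi_\gamma\in e^{\gamma t}L^2H^s$ for each $s$ and large $\gamma$. By the equation it lies in $e^{\gamma t}H^2H^{s-2}$. So \eqref{best} at index $s-2$ applies to it by density, and it is unique.

Now apply \eqref{best} to $e^{-bj\arctan(t/j)}\psi_\gamma$, with $0\le b\le1$. The commutator with the weight is absorbed uniformly in $j\ge1$. Letting $j\to\infty$, we find $\psi_\gamma\in e^{(\gamma+b)t}L^2H^{s-2}$. By uniqueness, $\psi_\gamma$ is independent of $\gamma$ and $s$. Letting $\gamma\to\infty$ in \eqref{best} shows that it vanishes for $t<0$.

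Thus $\cP$ is invertible on $\mathscr C$. So is $Z_+Z_-$, by integration along characteristics. By \eqref{diag} and Lemma \ref{sum}, the iteration $\mathbb PU^{j+1}=R\,\D U^j+R'F$ is a contraction in $\|\D\cdot\|_{s,\gamma}$ for each $s$ and large $\gamma$. Its limit is a solution $U\in\mathscr C$ of \eqref{sys}.

By \eqref{high} and \eqref{comp}, $\zeta$ obeys tame bounds in $L^2(0,T;H^s)$. The equation has the form $\pa_t^2\zeta=F+A_2\zeta+A_0\pa_t\zeta$, with $A_j$ tame of order $j$. Integrating it once in $t$, and the last term by parts, bounds $\pa_t\zeta$ with a fixed loss. Differentiating it bounds the higher time derivatives, each at the cost of one space derivative. This proves \eqref{tameest}. Taking $s=\sigma$, it also proves \eqref{causal} for the solution just constructed, when the source is cut off at $T'$.

\emph{Uniqueness.} Extend any smooth solution on $[0,T']$ to an element of $\mathscr C$. Its difference from the constructed solution solves \eqref{sys} with a source supported in $t\ge T'$. By \eqref{diag} with $\gamma\to\infty$, this difference vanishes for $t<T'$.
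\end{proof}

\section{Local well-posedness of \eqref{lag}}
\begin{proof}[Proof of Theorem \ref{thm2}]
Equation \eqref{lag} expresses $\pa_t^2\eta$ in terms of $(\eta,\pa_t\eta)$ at the same time. So it determines a formal Taylor series at $t=0$. By Borel's lemma, there is a smooth $\bar\bp=(\bar\eta,X,\mathfrak f)$ with the given data such that $\Phi(\bar\bp)$ vanishes to infinite order at $t=0$. Hypothesis \eqref{cond2} is \eqref{cond3} at $t=0$. By compactness, \eqref{cond3} holds on $[-T,2T]$ for small $T$.

Near $\bar\bp|_{[0,T]}$, consider the map
\[
\mathbf P(\bp)=\big(\Phi(\bp),\ \eta|_{t=0},\ \pa_t\eta|_{t=0},\ X,\ \mathfrak f\big).
\]
The function spaces involved are tame, since they are tame direct summands of spaces of smooth functions on tori. By Lemma \ref{ell}, $\mathbf P$ is smooth and tame. Its derivative is triangular, and Proposition \ref{linsolve} provides a tame inverse. This inverse is continuous in $\bp$, by \eqref{tameest} and the resolvent identity. By the Nash-Moser theorem, $\mathbf P$ has a smooth inverse on a neighborhood of $\mathbf P(\bar\bp)$.

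Let $F_{T_0}(t)=\Phi(\bar\bp)(t-T_0)$ for $t\ge T_0$, and $F_{T_0}(t)=0$ for $t\le T_0$. Since $\Phi(\bar\bp)$ is flat at $t=0$, the function $F_{T_0}$ is smooth and tends to $\Phi(\bar\bp)$ in $C^\infty$ as $T_0\to0$. Fix a small $T_0>0$. Then
\[
\bp=\mathbf P^{-1}(F_{T_0},\eta_0,\eta_1,X,\mathfrak f)
\]
is defined for all $(\eta_0,\eta_1,X,\mathfrak f)$ near the given data, and depends continuously on them. It satisfies $\Phi(\bp)=0$ on $[0,T_0]$. Nearby initial domains are represented as $\eta_0(\Omega)$. By the discussion after \eqref{lag}, this proves existence and continuous dependence.

For uniqueness, let $\tilde\eta$ be the flow map of another smooth solution with the same data, and put $\zeta=\tilde\eta-\eta$. Let $T_1$ be the largest time up to which $(\zeta,\pa_t\zeta)$ vanishes, and suppose that $T_1<T_0$. For $t$ near $T_1$, Taylor's formula and interpolation give, for some $\sigma'$,
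\[
\|\cL\zeta(t)\|_\sigma\le C\|(\zeta,\pa_t\zeta)(t)\|_{\sigma'}^2\le C\|(\zeta,\pa_t\zeta)(t)\|_0\,\|(\zeta,\pa_t\zeta)(t)\|_{2\sigma'} .
\]
The last factor tends to zero as $t\to T_1$. By \eqref{causal}, $\zeta$ vanishes slightly beyond $T_1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If a unit tangent vector is orthogonal to both $B_0$ and $\cB_0$, then these fields are collinear at that point. Hence $a>0$ there by \eqref{cond1}, and \eqref{cond2} holds.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Be} E. Bernardi, Lack of Gevrey solvability for a model operator, arXiv:2605.27054.
\bibitem{BN} E. Bernardi, T. Nishitani, Notes on tangent bicharacteristics and ill-posedness of the Cauchy problem, arXiv:2506.08481.
\bibitem{Gu} X. Gu, Well-posedness of axially symmetric incompressible ideal magnetohydrodynamic equations with vacuum under the Rayleigh-Taylor sign condition, arXiv preprint, December 2017.
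\bibitem{GW} X. Gu, Y. Wang, On the construction of solutions to the free-surface incompressible ideal magnetohydrodynamic equations, J. Math. Pures Appl. 128 (2019).
\bibitem{Ham} R. S. Hamilton, The inverse function theorem of Nash and Moser, Bull. Amer. Math. Soc. 7 (1982).
\bibitem{Hao} C. Hao, On the motion of free interface in ideal incompressible MHD, Arch. Ration. Mech. Anal. 224 (2017).
\bibitem{HL} C. Hao, T. Luo, A priori estimates for free boundary problem of incompressible inviscid magnetohydrodynamic flows, Arch. Ration. Mech. Anal. 212 (2014).
\bibitem{HY} C. Hao, S. Yang, Hadamard well-posedness and nonuniform dependence for the incompressible free-boundary ideal MHD equations, arXiv:2610.26268.
\bibitem{Ho77} L. H\"ormander, The Cauchy problem for differential equations with double characteristics, J. Analyse Math. 32 (1977).
\bibitem{Ho} L. H\"ormander, The Analysis of Linear Partial Differential Operators III, Springer, 1985.
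\bibitem{IPTT} M. Ifrim, B. Pineau, D. Tataru, M. Taylor, Sharp well-posedness for the free boundary MHD equations, arXiv:2412.15625.
\bibitem{IP} V. Ivrii, V. Petkov, Necessary conditions for the Cauchy problem for non-strictly hyperbolic equations to be well-posed, Russian Math. Surveys 29 (1974).
\bibitem{Lan} D. Lannes, Well-posedness of the water-waves equations, J. Amer. Math. Soc. 18 (2005).
\bibitem{Lin} H. Lindblad, Well-posedness for the motion of an incompressible liquid with free surface boundary, Ann. of Math. 162 (2005).
\bibitem{LL} S. Liu, T. Luo, On the 2D plasma-vacuum interface problems for ideal incompressible MHD, arXiv:2503.23336.
\bibitem{LX} S. Liu, Z. Xin, On the free boundary problems for the ideal incompressible MHD equations, arXiv:2311.06581.
\bibitem{Me} A. Melin, Lower bounds for pseudo-differential operators, Ark. Mat. 9 (1971).
\bibitem{Ni18} T. Nishitani, On the Cauchy problem for differential operators with double characteristics, a transition from non-effective to effective characteristics, Publ. Res. Inst. Math. Sci. 54 (2018).
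\bibitem{Ni22} T. Nishitani, A note on the Cauchy problem for $-D_0^2+2x_1D_0D_2+D_1^2+x_1^3D_2^2+\sum_{j=0}^2b_jD_j$, arXiv:2208.07534.
\bibitem{DLMF} NIST Digital Library of Mathematical Functions, Chapter 12.
\bibitem{Ol} F. W. J. Olver, Asymptotics and Special Functions, Academic Press, 1974.
\bibitem{ST} P. Secchi, Y. Trakhinin, Well-posedness of the plasma-vacuum interface problem, Nonlinearity 27 (2014).
\bibitem{STW} P. Secchi, Y. Trakhinin, T. Wang, Stability and existence of relativistic plasma-vacuum interfaces, arXiv:2604.26864.
\bibitem{SWZ} Y. Sun, W. Wang, Z. Zhang, Well-posedness of the plasma-vacuum interface problem for ideal incompressible MHD, Arch. Ration. Mech. Anal. 234 (2019).
\bibitem{T10} Y. Trakhinin, On the well-posedness of a linearized plasma-vacuum interface problem in ideal compressible MHD, J. Differential Equations 249 (2010).
\bibitem{T16} Y. Trakhinin, On well-posedness of the plasma-vacuum interface problem: the case of non-elliptic interface symbol, Commun. Pure Appl. Anal. 15 (2016).
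\bibitem{T18} Y. Trakhinin, On violent instability of a plasma-vacuum interface for an incompressible plasma flow and a nonzero displacement current in vacuum, arXiv:1812.08675.
\bibitem{Zw} M. Zworski, Semiclassical Analysis, Amer. Math. Soc., 2012.
\end{thebibliography}

\end{document}
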